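\documentclass[11pt]{amsart}

\usepackage{enumerate,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{questionstar}[theorem]{Question}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\def\le{\leqslant}
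\def\ge{\geqslant}

\begin{document}

\title{Continuous smoothing of planar Sobolev~homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a mollifier for homeomorphisms between planar open sets. It assigns to each homeomorphism $h$ a path of $\CC^\infty$-diffeomorphisms $h_t$ with the same image, which tends to $h$ as $t\to 0$. The dependence on $(h,t)$ is continuous in the norm of $\W^{1,p}$, for all $1\le p<\infty$ at once.
\end{abstract}
\maketitle

\section{Introduction}

Mollification shows that smooth functions are dense in a Sobolev space, and it does more. It joins every function to smooth ones by a path, the path depends continuously on the function, and the same path serves for every exponent. Unfortunately, it destroys injectivity. For homeomorphisms even the density statement, known as the Ball--Evans problem~\cite{Ba}, is difficult. In the plane it was proved by Iwaniec, Kovalev and Onninen~\cite{IKOhopf,IKO} for $1<p<\infty$ and by Hencl and Pratelli~\cite{HP} for $p=1$, and was later extended to classes of Orlicz and rearrangement invariant spaces~\cite{Ca,CGSS}. The recent preprints~\cite{OA} treat bounded domains in $\R^3$. In dimensions $n\ge4$ density fails for small $p$~\cite{HV,CHT}. See~\cite{He} for a survey.

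These theorems concern one mapping at a time. In the planar constructions the cells and scales are selected for the given homeomorphism and the given norm, and the outcome is a sequence. To our knowledge the following has not been settled.

\begin{question}
Can the approximating diffeomorphisms be chosen to depend continuously on the homeomorphism and on the accuracy? Can they be chosen independently of the exponent?
\end{question}

We show that in the plane both answers are affirmative, in the whole range $1\le p<\infty$ and for arbitrary open sets.

Let $\X,\Y\subset\R^2$ be nonempty homeomorphic open sets. Denote by $\HH$ the space of all homeomorphisms of $\X$ onto $\Y$, with the topology of locally uniform convergence. The space $\HH^p_{\loc}=\HH\cap\W^{1,p}_{\loc}$ carries in addition the convergence of differentials in $\LL^p_{\loc}$. The space $\HH^p$ consists of those $h\in\HH^p_{\loc}$ for which $Dh\in\LL^p(\X)$, with convergence measured by
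\begin{equation}\label{royden}
\norm{h-h'}_{\CC(\X)}+\norm{Dh-Dh'}_{\LL^p(\X)} .
\end{equation}
Here $\abs{Dh}$ is the Hilbert--Schmidt norm. Let $\mathcal A^p_\circ$ be the closure of $\CC^\infty_\circ(\X,\R^2)$ with respect to~\eqref{royden}, and put
\[\epsilon_\circ(x)=\tfrac12\min\{\dist(x,\partial\X),\,e^{-\abs{x}}\}.\]
We fix a smooth kernel $\mu\ge0$ with integral $1$, supported in the unit disk $\DD$. For a function $0\le\rho\le\epsilon_\circ$ we write
\[(f*\rho)(x)=\int_{\DD} f\big(x+\rho(x)\xi\big)\,\mu(\xi)\,d\xi .\]

\begin{theorem}\label{thmmain}
There is a continuous mapping $\HH\times[0,1]\to\HH$, $(h,t)\mapsto h_t$, with the following properties.
\begin{enumerate}[(i)]
\item $\abs{h_t-h}\le t\epsilon_\circ$ on $\X$. In particular, $h_0=h$.
\item For $t>0$, $h_t$ is a $\CC^\infty$-diffeomorphism of $\X$ onto $\Y$, and the mapping is continuous from $\HH\times(0,1]$ to $\CC^\infty(\X,\R^2)$.
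\item For every $1\le p<\infty$ it restricts to continuous mappings
\[\HH^p_{\loc}\times[0,1]\to\HH^p_{\loc}\qquad\text{and}\qquad\HH^p\times[0,1]\to\HH^p.\]
\item If $h\in\HH^p$, then $h_t-h\in\mathcal A^p_\circ$.
\item If $h\in\HH^1_{\loc}$ and $t>0$, then everywhere in $\X$
\[\abs{Dh_t}\le(1+t\epsilon_\circ)^2\,\abs{Dh}*\rho+4t\epsilon_\circ,\]
where $\rho>0$ depends on $(h,t)$ and satisfies $\rho+\abs{\nabla\rho}\le t\epsilon_\circ$.
\end{enumerate}
\end{theorem}

The main theorem of~\cite{IKO} also gives convergence on all of $\X$ for mappings that are only locally Sobolev, and it does not increase the energy
\[\EE_p[h]=\int_\X\big(\abs{\nabla u}^p+\abs{\nabla v}^p\big),\qquad h=(u,v).\]
Each of these features can be had with continuous dependence, if the construction is allowed to depend on $p$.

\begin{corollary}\label{corfine}
In each of the following cases there is a continuous deformation $(h,t)\mapsto h_t$, $0\le t\le1$, of the indicated space such that $h_0=h$, $h_t-h\in\mathcal A^p_\circ$, and $h_t$ is a $\CC^\infty$-diffeomorphism for $t>0$.
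\begin{enumerate}[(a)]
\item On $\HH^p_{\loc}$, $1\le p<\infty$, with
$\norm{h_t-h}_{\CC(\X)}+\norm{Dh_t-Dh}_{\LL^p(\X)}\le t$.
\item On $\HH^p$, $1<p<\infty$, with $\EE_p[h_t]\le\EE_p[h]$.
\end{enumerate}
\end{corollary}

Part (b) is false for $p=1$: a homeomorphism $(f(x_1),x_2)$ of the unit square, with $f$ absolutely continuous but not smooth, is the only minimizer of $\EE_1$ with its boundary values. One feature of~\cite{IKO} is not claimed here. Our deformations may change $h$ even where it is already a diffeomorphism.

The topology of spaces of surface homeomorphisms is well understood~\cite{LM,Ya}. Theorem~\ref{thmmain} transfers this knowledge to the Sobolev setting.

\begin{corollary}\label{cortop}
For $1\le p<\infty$ the inclusion $\HH^p_{\loc}\to\HH$ is a homotopy equivalence. If $\X$ is connected, then each component of $\HH^p_{\loc}$ is homeomorphic to $\ell^2\times\mathbb S^1$ when $\X$ is a topological disk or annulus, and to $\ell^2$ otherwise.
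\end{corollary}

All of this comes from a statement in which no Sobolev space appears. Let $Z$ be a metrizable space. A \emph{family} of mappings $f_z$, $z\in Z$, is one for which $f_z(x)$ is jointly continuous in $(z,x)$. It is a \emph{smooth family} if all derivatives in $x$ exist and are jointly continuous. Given a Riemannian metric $\Gamma$ on $\X$ and a number or continuous function $L$, a locally Lipschitz mapping $f\colon\X\to\R^k$ is called \emph{$L$-short} if for almost every $x$
\[\abs{Df(x)\xi}\le L\abs{\xi}_{\Gamma(x)}\qquad\text{for all }\xi\in\R^2.\]

\begin{theorem}\label{thmshort}
Let $h_z\colon\X\to\Y$ be a family of homeomorphisms and let $\epsilon>0$ be a continuous function on $Z\times\X$. There is a continuous function $\epsilon'>0$ with the following property. If $\Gamma_z$ is a smooth family of metrics on $\X$, and $\varphi_z$ is a smooth family of $1$-short mappings with $\abs{\varphi-h}\le\epsilon'$, then there is a smooth family of $(1+\epsilon)$-short diffeomorphisms $g_z$ of $\X$ onto $\Y$ with $\abs{g-h}\le\epsilon$.
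\end{theorem}

The point is that $\epsilon'$ does not depend on $\Gamma$. We may therefore take for $\varphi$ an ordinary mollification of $h$, and for $\Gamma$ essentially the metric that it induces.

Let us outline the proof. As in~\cite{IKO}, we modify a homeomorphism over convex sets of the target, keep it injective by the Rad\'o--Kneser--Choquet theorem, and smooth it along curves in the spirit of Munkres~\cite{Mu}. Discrete choices are avoided by letting disks grow out of points, a device that Colding and Minicozzi~\cite{CM} use for harmonic replacement in families. A first pass, with harmonic mappings, produces a smooth family near $h$ with no control of derivatives. A second pass makes this family short. It uses minimizers of an exponential energy, both components of which solve the same linear equation. The principle that shortening a planar disk removes its folds goes back, for monotone mappings, to Petrunin and Stadler~\cite{PS1,PS2}. Here we need diffeomorphisms, pointwise bounds up to the boundary, and continuous dependence.

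\section{Short mappings and preliminaries}

\subsection{Families}
We usually omit the parameter $z$. The inverses of a family of homeomorphisms onto $\Y$ again form a family. We shall often ask a positive function to be \emph{small}. Each such request can be met, near any given point, by a positive constant bound. Thus it amounts to a bound by a positive lower semicontinuous function, and the next lemma applies.

\begin{lemma}\label{lemrho}
Let $\beta>0$ be lower semicontinuous on an open set $\Omega\subset Z\times\R^2$. There is a smooth family $\rho$ on $Z\times\R^2$, positive on $\Omega$ and zero elsewhere, such that $\rho+\abs{\nabla\rho}\le\beta$ on $\Omega$.
\end{lemma}

\begin{proof}
Take a continuous function $\beta_1$ that vanishes off $\Omega$ and satisfies $0<\beta_1\le\min\{\beta,1\}$ on $\Omega$. Enumerate the rational disks as $B_1,B_2,\dots$. Let $\chi_i\ge0$ be smooth and positive exactly on $B_i$, with $\norm{\chi_i}_{\CC^i}\le2^{-i-2}$. Put $\rho(z,x)=\sum_i\chi_i(x)\min_{\overline{B_i}}\beta_1(z,\cdot)$.
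\end{proof}

\subsection{Mollification}
If $g$ has locally integrable derivatives, then
\begin{equation}\label{dmoll}
D(g*\rho)(x)=\int_\DD Dg(x+\rho\xi)\,(I+\xi\otimes\nabla\rho)\,\mu(\xi)\,d\xi .
\end{equation}
Call a family $g$ \emph{regular} on an open set $\Omega\subset Z\times\X$ if every point of $\Omega$ has a neighborhood in which the mappings $g_z$ are Lipschitz, with $Dg_z$ almost everywhere in a fixed compact convex set of invertible matrices.

\begin{lemma}\label{lemmoll}
Let $g\colon\X\to\Y$ be a family of homeomorphisms that is regular on $\Omega$, and let $\rho$ be as in Lemma~\ref{lemrho}, with $\rho+\abs{\nabla\rho}$ small. Then $g*\rho$ is a family of homeomorphisms of $\X$ onto $\Y$. It equals $g$ off $\Omega$, and on $\Omega$ it is a smooth family with invertible differential.
\end{lemma}

\begin{proof}
Smoothness on $\Omega$ is clear, and the differential is invertible by~\eqref{dmoll}. Let $\Omega_z$ be the slice of $\Omega$ and $O=g_z(\Omega_z)$. For small $\rho$ we have $\abs{g*\rho-g}\le\frac12\min\{1,\dist(g,\partial O)\}$ on $\Omega_z$. The linear homotopy between $g$ and $g*\rho$ is then proper as a mapping into $O$. Hence $g*\rho\colon\Omega_z\to O$ is a proper local diffeomorphism of degree $\pm1$ on each component, and so a bijection.
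\end{proof}

The following situation will produce regular families. Suppose that a family is continuously differentiable up to a smooth arc from either side, jointly with the parameter. Suppose also that the two one-sided differentials are invertible and have the same orientation. They agree on the tangent line, so the determinant is affine along the segment that joins them. Thus the family is regular near the arc.

\subsection{Harmonic replacement}
Let $g\colon\X\to\Y$ be a family of homeomorphisms. Let $D=B(a,R)\Subset\Y$, where $R=R(z)\ge0$ is continuous, and put $U=g^{-1}(D)$. Define $g'$ to be $g$ outside $U$, and in $U$ the mapping with harmonic coordinates and boundary values $g$. By the Rad\'o--Kneser--Choquet theorem~\cite{Du}, $g'$ is a homeomorphism of $\X$ onto $\Y$ and a diffeomorphism of $U$ onto $D$. If $g\in\W^{1,p}_{\loc}$ and $1<p<\infty$, the same holds with $p$-harmonic coordinates, and then $g'$ is the unique minimizer of $\EE_p$ in $g+\W^{1,p}_\circ(U)$. This is due to Alessandrini and Sigalotti~\cite{AS}; see~\cite[Theorem~2.5 and Proposition~2.6]{IKO}.

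\begin{lemma}\label{lemharm}
In both cases $g'$ is a family. In the harmonic case, if $g$ is a smooth family with invertible differential on an open set $\Omega$, then $g'$ is regular on $\Omega\cup\{(z,x)\colon g_z(x)\in D\}$.
\end{lemma}

\begin{proof}
Let $z_n\to z$. If $R(z)=0$, continuity follows from $\abs{g'-g}\le2R$. Otherwise, since the complements of the domains $U$ are connected and unbounded, the boundary estimate in terms of the Wiener integral~\cite[Theorem~6.18]{HKM} holds with uniform constants. Together with interior estimates it makes the mappings $g'_{z_n}$ equicontinuous. Any limit is ($p$-)harmonic in $U_z$. It equals $g_z$ outside $\overline{U_z}$, hence also on $\partial U_z$. By the comparison principle it is $g'_z$.

In the harmonic case it follows that $g'$ is a smooth family over $D$. It remains to consider points $(z,x)\in\Omega$ with $\abs{g_z(x)-a}=R(z)$. Suppose first that $R(z)>0$. Near $x$ the curve $\partial U$ and the boundary data form smooth families. By the local Schauder estimates, $Dg'$ is jointly continuous up to $\partial U$ from inside. The harmonic function $\langle g'-a,\,g(x)-a\rangle$ has a maximum at $x$. By Hopf's lemma $Dg'(x)$, like $Dg(x)$, sends the inner normal transversally into $D$. Thus $g'$ is regular near $(z,x)$.

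Now let $R(z)=0$, and let $z_n\to z$ with $R(z_n)>0$. After translation and dilation by $1/R(z_n)$, the domains $U_{z_n}$ converge smoothly to an ellipse and the boundary data to the linear mapping $Dg_z(x)$. By the Schauder estimates $\sup_{U_{z_n}}\abs{Dg'_{z_n}-Dg_z(x)}\to0$, and again $g'$ is regular.
\end{proof}

\subsection{The short replacement}
Inequalities between symmetric matrices are understood in the sense of quadratic forms.

\begin{proposition}\label{proshort}
Let $G$ be a smooth family of positive definite matrices on $\overline\DD$. Let $\psi\colon\overline\DD\to\R^2$ be a smooth family with $\psi=\id$ on $\partial\DD$ and $D\psi^\T D\psi<G$ on $\overline\DD$. Then there is a smooth family of diffeomorphisms $f\colon\overline\DD\to\overline\DD$ with
\[f=\id\ \text{ on }\partial\DD,\qquad Df^\T Df<G\ \text{ on }\overline\DD .\]
Moreover, $f_z=\id$ whenever $G_z$ does not depend on $x$.
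\end{proposition}

\begin{proof}
Put $S(x,A)=G^{-1/2}A^\T A\,G^{-1/2}$. The largest eigenvalue of $S(x,D\psi)$ over $\overline\DD$ is a continuous function $\lambda(z)<1$. With $m=3/(1-\lambda)$, and $q\ge1$ to be chosen, let
\[H(x,A)=\tr e^{m(S-I)}+\tfrac18\tr S,\qquad W=e^{qH}.\]
Each $\tr S^k$ is a power of a Schatten norm of $AG^{-1/2}$, so $H$ is smooth and uniformly convex in $A$. Note that $H<1$ implies $A^\T A<G$, and that $H(x,sD\psi)\le\frac12$ for $0\le s\le1$. Consider the system
\begin{equation}\label{system}
\Div W_A(x,Df)=0\ \text{ in }\DD,\qquad f=s\cdot\id\ \text{ on }\partial\DD .
\end{equation}
A smooth solution is the unique minimizer of $\int W(x,Df)$ with its boundary values. Set $V=W(x,Df)^{1/2}\ge1$. Comparison with $s\psi$ gives
\begin{equation}\label{energy}
\int_\DD V^2\le\pi e^{q/2}.
\end{equation}

\emph{An a priori estimate.} We claim that if $q$ is large, then a solution $f\in\CC^\infty(\overline\DD)$ with $H(x,Df)\le1$ in fact satisfies $H(x,Df)\le\frac34$. In this proof the constants $C$ are independent of $q$ and $s$, and locally uniform in $z$. We have $\abs{Df}\le C$, and along $f$
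\begin{equation}\label{structure}
\begin{gathered}
W_{AA}\ge qV^2/C,\qquad\abs{W_{AA}}+\abs{W_{Ax}}\le Cq^2V^2,\\
\abs{\nabla V}^2\le Cq^2V^2(1+\abs{D^2f}^2).
\end{gathered}
\end{equation}
Let $M=\max V$ be attained at $x_\circ\in\overline\DD$, or let $x_\circ$ be any other point of $\overline\DD$. For small $r$ write
\[B_r=B(x_\circ,r)\cap\DD,\qquad E(r)=\int_{B_r}V^2(1+\abs{D^2f}^2).\]

Suppose first that $B(x_\circ,2r)\subset\DD$. Let $\mathbb A=B_{2r}\setminus B_r$, and let $\eta$ be a cutoff that passes from $1$ to $0$ across $\mathbb A$, with $\abs{\nabla\eta}\le C/r$. For $k=1,2$ put $w=\partial_kf-c_k$, where the components of $c_k$ are medians of those of $\partial_kf$ over $\mathbb A$. Differentiate~\eqref{system} in $x_k$ and test with $\eta^2w$. By~\eqref{structure} and Young's inequality,
\begin{equation}\label{cacc}
\int\eta^2V^2\abs{D\partial_kf}^2\le Cq^2\int V^2\big(\abs{\nabla\eta}^2\abs{w}^2+\eta^2\big).
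\end{equation}

Otherwise take $\mathbb A=B_{8r}\setminus B_{4r}$ and the corresponding cutoff. Pass to polar coordinates, in which the system has the same structure. Let $\partial_k$ be the angular derivative and $w=\partial_k(f-s\psi)$. Since $w=0$ on $\partial\DD$, the same computation gives~\eqref{cacc}. The system itself bounds the second radial derivative of $f$ by $Cq(1+\abs{D\partial_kf})$.

In both cases Poincar\'e's inequality applies to $Vw$ on $\mathbb A$. In the first case we apply it to the positive and negative parts of the components, each of which vanishes on half of $\mathbb A$. Since $\abs{w}\le C$,
\[r^{-2}\int_{\mathbb A}V^2\abs{w}^2\le C\int_{\mathbb A}\abs{D(Vw)}^2\le Cq^2\big(E(8r)-E(r)\big).\]
Altogether, with $\Lambda=Cq^6\ge1$,
\[E(r)\le Cq^4r^{-2}\int_\DD V^2,\qquad E(r)\le\Lambda\big(E(8r)-E(r)\big)+\Lambda r^2M^2 .\]
We now fill the hole, following Widman~\cite{Wi}. The function $E^*(r)=E(r)+r^2M^2$ satisfies
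\begin{equation}\label{decay}
E^*(r)\le\frac{\Lambda}{1+\Lambda}\,E^*(8r).
\end{equation}
By Poincar\'e's inequality and~\eqref{structure}, the averages of $V$ over $B_{r/8}$ and $B_r$ differ by at most $Cq\,E^*(r)^{1/2}$. Take $x_\circ$ with $V(x_\circ)=M$ and sum over the radii $8^{-i}r$. By~\eqref{decay},
\[M\le Cr^{-1}\norm{V}_{\LL^2}+Cq^7E^*(r)^{1/2}\le Cq^9r^{-1}\norm{V}_{\LL^2}+Cq^7rM .\]
For $r=q^{-8}$ and large $q$ the last term can be absorbed. In view of~\eqref{energy},
\[e^{q\max H(x,Df)}=M^2\le Cq^{34}e^{q/2},\]
which proves the claim. The threshold for $q$ is locally bounded in $z$, so we may fix a continuous $q=q(z)$ above it.

\emph{Existence.} Consider the set of $s\in[0,1]$ for which~\eqref{system} has a solution $f\in\CC^\infty(\overline\DD)$ with $H(x,Df)<1$. It contains $0$. It is open by the implicit function theorem, because the linearized system is coercive and has smooth coefficients. It is also closed. Indeed, \eqref{decay} and Morrey's lemma give a uniform $\CC^{1,\alpha}(\overline\DD)$ bound, Schauder theory~\cite{GM} bounds all higher derivatives, and the inequality $H\le\frac34$ passes to the limit. Let $f$ be the solution for $s=1$. The bounds are locally uniform in $z$ and the solution is unique, so $f$ is a smooth family. If $G$ does not depend on $x$, then the identity solves~\eqref{system}.

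\emph{Injectivity.} Differentiation gives $W_A(x,Df)=Df\,\sigma$, where
\[\sigma=2qW\,G^{-1/2}\big(me^{m(S-I)}+\tfrac18I\big)G^{-1/2}\]
is smooth, symmetric and positive definite on $\overline\DD$. So for each unit vector $e$ the function $u=\langle f,e\rangle$ solves $\Div(\sigma\nabla u)=0$, with boundary values $\langle x,e\rangle$. Such a function has no critical points in $\DD$, by the Rad\'o--Kneser--Choquet theorem for this equation~\cite{AN,BMN}. On $\partial\DD$ its tangential derivative vanishes only at $\pm e$, where Hopf's lemma applies. Thus $Df$ is invertible on $\overline\DD$, and since $f=\id$ on $\partial\DD$, it is a diffeomorphism of $\overline\DD$.
\end{proof}

\subsection{Gluing across a circle}
No parameter is involved in the next lemma, and its constant $C$ is absolute.

\begin{lemma}\label{lemglue}
Let $K$ be a closed smooth Jordan domain with a Riemannian metric. Let $1\le L\le2$ and $100\delta\le w\le R/100$. Let $f\colon K\to\R^2$ be Lipschitz, with $\abs{f-a}\ge5R$ on $\partial K$. Suppose that $f$ is $L$-short on an open set $V$ with
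\[f^{-1}\big(B(a,R-\delta)\big)\subset V\subset f^{-1}\big(B(a,R)\big),\]
and that $\Phi\colon K\to\R^2$ is $L$-short, with $\abs{\Phi-f}\le\delta$ on $K\setminus V$. Then there is an $(L+C\delta/w+Cw/R)$-short mapping $\Phi'$ on $K$ such that $\abs{\Phi'-f}\le Cw$ on $K$ and $\Phi'=\Phi$ near $\partial K$.
\end{lemma}

\begin{proof}
Let $d$ be the length metric of $K$. Cut a path from $x$ to $x'$ at its first and last points outside $V$, and use $\Phi$ on the middle part. This gives
\[\abs{f(x)-f(x')}\le L\,d(x,x')+2\delta .\]
Consequently, if $F\colon\R^2\to\R$ is $\lambda$-Lipschitz, then
\[F^\flat(x)=\inf_{x'\in K}\big(F(f(x'))+\lambda L\,d(x,x')\big)\]
is $\lambda L$-short and satisfies $F\circ f-2\lambda\delta\le F^\flat\le F\circ f$.

Let $\Psi$ be the radial mapping about $a$ whose profile is piecewise linear, takes the values $0,R,R,2R$ at the radii $0,R-5w,R+5w,2R$, and is the identity beyond $2R$. It is $(1+Cw/R)$-Lipschitz and $\abs{\Psi-\id}\le5w$. For $y_i\in w\mathbb Z^2$ put $B_i=B(y_i,2w)$. On $f^{-1}(B_i)$ there is an $(L+Cw/R)$-short mapping $\Phi_i$ within $C\delta$ of $\Psi\circ f$:
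\begin{itemize}
\item If $B_i\subset B(a,R-\delta)$, take $\Phi_i=\Psi\circ f$.
\item If $B_i$ is disjoint from $B(a,R)$, take $\Phi_i=\Psi\circ\Phi$.
\item Otherwise $B_i$ lies within $5w$ of the circle $\partial B(a,R)$. On $B_i$ we then have $\Psi=c\circ F$, where $c$ parametrizes the circle by arc length and $F$ is a branch of $R\arg(y-a)$. Extend $F$ to a $(1+Cw/R)$-Lipschitz function on $\R^2$ and take $\Phi_i=c\circ F^\flat$.
\end{itemize}
Let $F_i(y)=2w-\abs{y-y_i}$ and $b_i=\max\{F_i^\flat,0\}$. Then $b_i$ vanishes outside $f^{-1}(B_i)$, these sets have bounded overlap, and $\sum b_i\ge w$. So the functions $\chi_i=b_i/\sum_k b_k$ are $C/w$-short. Put $\Phi'=\sum\chi_i\Phi_i$. All the assertions follow from this formula and from
\[D\Phi'=\sum\chi_i\,D\Phi_i+\sum(\Phi_i-\Psi\circ f)\otimes\nabla\chi_i .\qedhere\]
\end{proof}

\section{The proof}

\subsection{Scheme of the proof}
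We cover $\Y$ by disks of $N$ colors, where $N$ is an absolute constant. Disks of the same color are far apart, so all of them can be treated at once. In Step~1 we run through the colors with the harmonic replacement. In Steps~2 and~3 we run through them again with the short replacement, which proves Theorem~\ref{thmshort}. Theorem~\ref{thmmain} is deduced in Step~4.

From now on $C$ denotes absolute constants, and $c_\circ>0$ is an absolute constant that is small in terms of $N$ and of all of them.

\subsection{Covering of $\Y$ by disks}\label{secdisks}
A \emph{scale function} is a continuous function $\Delta$ on $Z\times\R^2$ that is positive on $Z\times\Y$, zero elsewhere, bounded by $c_\circ$, and $c_\circ$-Lipschitz in $y$. Fix a continuous $\vartheta\colon\R\to[0,1]$ that equals $1$ on $[1,4]$ and vanishes outside $(\frac12,8)$. To each $n\ge0$ and $a\in\Y\cap2^{-n}\mathbb Z^2$ assign the disk
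\[B(a,R),\qquad R=R(z)=2^{-n}\vartheta\big(2^n\Delta(z,a)\big),\]
and the color $(n\bmod5,\ 2^na\bmod1000)$. Number the colors $1,\dots,N$. The nonempty disks have three properties.
\begin{enumerate}[(D1)]
\item They are locally finite in $Z\times\Y$, and $R\le2\Delta(a)$.
\item For distinct disks of one color, the closed disks $\overline B(a,10\Delta(a))\subset\Y$ are disjoint.
\item The smaller disks $B(a,R-\Delta(a)/20)$ cover $\Y$.
\end{enumerate}
The first is immediate. If two disks in (D2) met, their indices $n$ would differ by at most $4$, hence agree, and then the centers would be less than $1000\cdot2^{-n}$ apart, hence equal. For (D3), given $y$, choose $n$ with $\frac32\le2^n\Delta(y)\le3$ and the lattice point $a$ nearest to $y$. Then $R=2^{-n}\ge\Delta(a)/4$ and $\abs{y-a}\le R/\sqrt2$.

For a function $\lambda\ge0$ let $O_j[\lambda]$ be the union of the disks $B(a,R-\lambda(a)\Delta(a))$ with colors at most $j$. A disk of nonpositive radius is empty.

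Now let $h$ and $\epsilon$ be as in Theorem~\ref{thmshort}. By Lemma~\ref{lemrho} there is a scale function $\Delta$ so small that the functions
\[\kappa_j=\Delta^{4^{-j}},\qquad j=0,\dots,N,\]
satisfy $\kappa_N(h)\le\epsilon$ and $10(N+1)\Delta(h)\le\epsilon$ on $Z\times\X$. We put $\epsilon'=\frac12\Delta(h)^2$. Let $\Gamma$ and $\varphi$ be given.

\section*{Step 1}
We first find a smooth family of diffeomorphisms $g\colon\X\to\Y$ with $\abs{g-h}\le\epsilon'$. In this step only, the disks are those of the scale function $\Delta_1=\Delta^2/(12N)$.

Suppose that $g$ is a family of homeomorphisms with $\abs{g-h}\le6j\Delta_1(h)$, which is a smooth family with invertible differential on the open set $\{g\in O_j[0]\}$. For $j=0$ we can take $g=h$. Perform the harmonic replacement over all disks of color $j+1$. By Lemma~\ref{lemharm} the result $g'$ is regular on
\[\Omega=\{g\in O_{j+1}[0]\}=\{g'\in O_{j+1}[0]\},\]
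and by (D1) we have $\abs{g'-g}\le5\Delta_1(h)$. Apply Lemma~\ref{lemmoll} on $\Omega$, moving points by at most $\Delta_1(h)$. The new family satisfies the hypothesis with $j+1$ in place of $j$. Since $O_N[0]=\Y$, we are done after $N$ stages.

\section*{Step 2}
We return to the disks of $\Delta$. For $j=0,\dots,N$ we shall construct a smooth family of diffeomorphisms $g\colon\X\to\Y$ such that
\begin{enumerate}
\item[$(A_j)$] $\abs{g-h}\le10(j+1)\Delta(h)$;
\item[$(B_j)$] $g$ is $(1+\kappa_j(h))$-short on $g^{-1}(O_j[\kappa_j])$;
\item[$(C_j)$] for each $z$ there is a $(1+\kappa_j(h))$-short mapping $\Phi\colon\X\to\R^2$ with $\abs{\Phi-g}\le\kappa_j(h)\Delta(h)$.
\end{enumerate}
No continuity of $\Phi$ in $z$ is required. For $j=0$ take the family from Step~1, and $\Phi=\varphi$. For $j=N$ we obtain Theorem~\ref{thmshort}, because $O_N[\kappa_N]=\Y$ by (D3).

Suppose that $g$ satisfies these conditions for some $j<N$. Fix a disk $D=B(a,R)$ of color $j+1$, restrict $z$ to the open set where $R>0$, and put $U=g^{-1}(D)$. While we work with this disk, we abbreviate
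\[\Delta=\Delta(a),\qquad\kappa=\kappa_j(a),\qquad\delta=\kappa\Delta,\qquad K=g^{-1}\big(\overline B(a,10\Delta)\big).\]
By $(A_j)$ and the choice of $c_\circ$, the values of $\Delta(h)$ and $\kappa_j(h)$ on $K$ differ from $\Delta$ and $\kappa$ by a factor less than $2$. So do the values of these functions at the centers of the disks that meet $g(K)$.

Let $F$ be the union of the closed disks $\overline B\big(a',R'-\kappa_j(a')^{1/2}\Delta(a')\big)$ with colors at most $j$ and nonnegative radius. It is upper semicontinuous in $z$. Near $D$, the $\kappa^{1/2}\Delta/C$-neighborhood of $F$ lies in $O_j[\kappa_j]$.

\subsection*{Step 2a} (A short mapping that agrees with $g$ over $F$) There is a smooth family $\Phi^*$ on $\overline U$ such that
\begin{equation}\label{phistar}
\Phi^*\text{ is }(1+C\kappa^{1/2})\text{-short},\quad\abs{\Phi^*-g}\le C\delta,\quad\Phi^*=g\text{ near }g^{-1}(F).
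\end{equation}
To see this, fix $z_\circ$ and mollify the mapping $\Phi$ of $(C_j)$ near $\overline U$. Take a smooth cutoff $\chi$ with support in $O_j[\kappa_j]$, equal to $1$ near $F\cap\overline D$, and with $\abs{\nabla\chi}\le C/(\kappa^{1/2}\Delta)$. Consider
\[\chi(g)\,g+(1-\chi(g))\,\Phi .\]
At $z_\circ$ it satisfies~\eqref{phistar}, because $g$ is short over the support of $\chi$ and the term containing $\nabla\chi$ contributes at most $C\delta/(\kappa^{1/2}\Delta)$. With the same $\chi$ and $\Phi$, and a larger $C$, it satisfies~\eqref{phistar} for all $z$ near $z_\circ$. The conditions~\eqref{phistar} are convex, so a partition of unity in $z$ gives $\Phi^*$.

\subsection*{Step 2b} (The replacement) Choose a continuous $\beta=\beta(z)$ with $0<\beta\le\min\{\delta,R/2\}$. Take it so small that every radial segment of length $\beta$ in $\overline D$ has a preimage under $g$ of $\Gamma$-length at most $\delta$. We call
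\[\Sigma=\{x\in\overline U\colon\abs{g(x)-a}\ge R-\beta\}\]
the \emph{layer}. Let $\zeta=\zeta_\circ\big((R-\abs{g-a})/\beta\big)$, where $\zeta_\circ$ is a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Let $\theta=\theta(z)\in[0,1]$ be continuous, with $\theta=0$ if $R\le\delta$ and $\theta=1$ if $R\ge2\delta$. On $\overline U$ define
\[\psi=g+\theta\zeta\,(\Phi^*-g),\qquad G=(1+\kappa)\,D\psi^\T D\psi+\theta\kappa\,\Gamma .\]
Then $\psi=g$ on $\partial U$, the matrix $G$ is positive definite, and $D\psi^\T D\psi<G$. Identify $\overline U$ with $\overline\DD$ by means of $(g-a)/R$, normalize the target in the same way, and apply Proposition~\ref{proshort}. We obtain a smooth family of diffeomorphisms $g'\colon\overline U\to\overline D$ with
\[g'=g\ \text{ on }\partial U,\qquad Dg'^{\,\T}Dg'<G .\]
If $R\le\delta$, then $G$ is constant in these coordinates, and so $g'=g$.

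Do this for every disk of color $j+1$, and put $g'=g$ elsewhere. The result is a family of homeomorphisms of $\X$ onto $\Y$, defined for all $z\in Z$. It is regular on $Z\times\X$, by the observation that follows Lemma~\ref{lemmoll}.

\subsection*{Step 2c} (Where $g'$ is short) If $\psi=\Phi^*$ near a point of $U$, then by~\eqref{phistar} the mapping $g'$ is $(1+C\kappa^{1/2})$-short at that point. This happens on $g^{-1}(F)$. When $R\ge2\delta$ it also happens throughout $U\setminus\Sigma$.

We claim that if $x\in\Sigma$, or if $R<2\delta$ and $x\in U$, then
\begin{equation}\label{layer}
\abs{g'(x)-g(x)}+\dist(g'(x),\partial D)\le C\delta .
\end{equation}
The second case is trivial. In the first, join $x$ to $\partial U$ by the preimage under $g$ of a radial segment. This path has $\Gamma$-length at most $\delta$, and its images under $g$ and $\Phi^*$ have length at most $2\delta$. Since $\zeta$ is monotone along it and $\abs{\Phi^*-g}\le C\delta$, its image under $\psi$ has length at most $C\delta$. Its $G$-length is therefore at most $C\delta$, and so is the length of its image under $g'$. As $g'=g$ at its endpoint, \eqref{layer} follows.

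Thus if $g'$ fails to be $(1+C\kappa^{1/2})$-short at $x\in U$, then $g'(x)$ lies within $C\delta$ of $\partial D$ and within $C\delta$ of a point outside $F$. Since $\kappa_{j+1}=\kappa_j^{1/4}$ is much larger than $\kappa_j^{1/2}$, such a point $g'(x)$ does not belong to $O_{j+1}[\kappa_{j+1}/2]$. Outside the sets $U$ we may use $(B_j)$. We conclude that
\begin{equation}\label{almostB}
g'\text{ is }\big(1+C\kappa_j(h)^{1/2}\big)\text{-short on }(g')^{-1}\big(O_{j+1}[\kappa_{j+1}/2]\big).
\end{equation}

\section*{Step 3}
We next find a short mapping near $g'$. Fix $z$, and take $\Phi$ from $(C_j)$. For a disk with $R\le\kappa^{1/3}\Delta$ we leave $\Phi$ alone, since $\abs{\Phi-g'}\le C\kappa^{1/3}\Delta$ on $K$. For a larger disk we apply Lemma~\ref{lemglue} on $K$, with
\[f=g',\qquad V=U\setminus\Sigma,\qquad L=1+C\kappa^{1/2},\qquad w=\kappa^{2/3}\Delta,\]
and with $C\delta$ in place of $\delta$. Its hypotheses hold by Step~2c and~\eqref{layer}. By (D2) these modifications do not interfere with one another. They produce a mapping $\Phi'\colon\X\to\R^2$ such that
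\begin{equation}\label{almostC}
\Phi'\text{ is }\big(1+C\kappa_j(h)^{1/3}\big)\text{-short},\qquad\abs{\Phi'-g'}\le C\kappa_j(h)^{1/3}\Delta(h).
\end{equation}

Finally, replace $g'$ by $g'*\rho$, using Lemma~\ref{lemmoll} with $\Omega=Z\times\X$. Take $\rho$ so small that $g'$ oscillates by at most $\kappa_j(h)\Delta(h)$ on each disk $B(x,\rho(x))$. Then $(A_{j+1})$ follows from $\abs{g'-g}\le8\Delta(h)$, and $(C_{j+1})$ follows from~\eqref{almostC}. If $(g'*\rho)(x)\in O_{j+1}[\kappa_{j+1}]$, then~\eqref{almostB} applies throughout $B(x,\rho(x))$. By~\eqref{dmoll} and the continuity of $\Gamma$, we get $(B_{j+1})$ once $\rho+\abs{\nabla\rho}$ is small. This completes the induction and the proof of Theorem~\ref{thmshort}. \qed

\section*{Step 4}
Let $h$ be a family of homeomorphisms and let $0<\epsilon\le\epsilon_\circ$ be continuous on $Z\times\X$. Take $\epsilon'$ from Theorem~\ref{thmshort}. By Lemma~\ref{lemrho} choose $\rho$, positive exactly on $Z\times\X$, such that $\rho+\abs{\nabla\rho}\le\epsilon$ and $\abs{h*\rho-h}\le\epsilon'$. Apply the theorem to
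\[\varphi=h*\rho,\qquad\Gamma=D\varphi^\T D\varphi+\rho^2I .\]
We get a smooth family of diffeomorphisms $g$ with $\abs{Dg}\le(1+\epsilon)(\abs{D\varphi}+2\epsilon)$. By~\eqref{dmoll}, for those $z$ for which $h_z\in\W^{1,1}_{\loc}$,
\begin{equation}\label{pointwise}
\abs{g-h}\le\epsilon,\qquad\abs{Dg}\le(1+\epsilon)^2\,\abs{Dh}*\rho+4\epsilon .
\end{equation}
The first inequality holds for all $z$. For $\abs{\xi}\le1$ the mapping $x\mapsto x+\rho(x)\xi$ is a diffeomorphism of $\X$ with Jacobian at least $\frac12$. Hence the operator $f\mapsto f*\rho$ has norm at most $2$ on $\LL^p(\X)$, $1\le p<\infty$.

\begin{lemma}\label{lemconv}
Let $1\le p<\infty$, and let $K'\subset\X$ be a compact neighborhood of a compact set $K$. Suppose that $h_n\to h$ in $\HH^p_{\loc}$, and that $h_n,g_n,\epsilon_n,\rho_n$ are related as above, with $\epsilon_n\to0$ uniformly on $K'$. Then $Dg_n\to Dh$ in $\LL^p(K)$.
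\end{lemma}

\begin{proof}
The operators $f\mapsto f*\rho_n$ are uniformly bounded, and on $K'$ they converge to the identity for continuous $f$. So $\abs{Dh_n}*\rho_n\to\abs{Dh}$ in $\LL^p$ on a neighborhood of $K$. By~\eqref{pointwise}, on this neighborhood $Dg_n=A_n+o(1)$ in $\LL^p$, where $\abs{A_n}\le\abs{Dh}$. Since $g_n\to h$ uniformly there, $A_n\to Dh$ weakly in $\LL^1(K)$. Where $Dh=0$ we have $A_n=0$, and on the rest $K_+$ of $K$,
\[\int_{K_+}\frac{\abs{A_n-Dh}^2}{\abs{Dh}}\le2\int_{K_+}\Big\langle Dh-A_n,\frac{Dh}{\abs{Dh}}\Big\rangle\longrightarrow0 .\]
Thus $A_n\to Dh$ in measure, and in $\LL^p(K)$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Take $Z=\HH\times(0,1]$, the family $(h,t)\mapsto h$, and $\epsilon=t\epsilon_\circ$. Let $h_t$ be the resulting diffeomorphism, and put $h_0=h$. Properties (i), (ii) and (v) hold by construction, and continuity at $t=0$ follows from (i). Continuity in $\HH^p_{\loc}$ follows from (ii) when $t>0$, and from Lemma~\ref{lemconv} when $t=0$.

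For $\HH^p$ we must also control the part of $\X$ outside large compact sets. There $h_t-h$ is uniformly small by (i). Given a compact set $K\subset\X$, there is a larger one $K'$ such that the disks $B(x,\epsilon_\circ(x))$ with $x\notin K'$ miss $K$. By (v),
\[\norm{Dh_t}_{\LL^p(\X\setminus K')}\le C\norm{Dh}_{\LL^p(\X\setminus K)}+C\norm{\epsilon_\circ}_{\LL^p(\X\setminus K)} .\]
For large $K$ the right side is uniformly small along any convergent sequence in $\HH^p$. This proves (iii). Finally, a continuous function that tends to $0$ at $\partial\X$ and at infinity, and has gradient in $\LL^p$, belongs to $\mathcal A^p_\circ$, by truncation and mollification. This gives (iv).
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{corfine}]
(a) Let $Z=\HH^p_{\loc}\times(0,1]$. Cover $\X$ by compact sets $K_i$, $i\ge1$, with a locally finite system of compact neighborhoods $K_i'$. By Lemma~\ref{lemconv}, the inequality
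\[\norm{Dg-Dh}_{\LL^p(K_i)}\le2^{-i-1}t\]
holds in Step~4 whenever $\epsilon$ is small enough on $K_i'$, locally uniformly in $(h,t)$. Choose a continuous $\epsilon\le t\epsilon_\circ$ that meets all these requirements, and let $h_t=g$.

(b) Fix a scale function $\Delta_\circ$ that does not depend on a parameter and vanishes at infinity. For $t>0$ use the disks of $t\Delta_\circ$. Let $\mathbf R_t$ denote the $p$-harmonic replacement over all disks of one color, and let $\mathbf R_0$ be the identity. It does not increase $\EE_p$.

We claim that $(h,t)\mapsto\mathbf R_th$ is continuous on $\HH^p\times[0,1]$. Let $(h_n,t_n)\to(h,t)$. Then $\mathbf R_{t_n}h_n\to\mathbf R_th$ uniformly, by Lemma~\ref{lemharm} and because the replacement moves points by at most $5t\Delta_\circ(h)$. Let $\omega$ be smooth and compactly supported in the union of the sets $h^{-1}(D)$; if $t=0$, let $\omega=0$. For large $n$ the mapping $h_n+\omega$ is a competitor for $\mathbf R_{t_n}h_n$. So
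\[\limsup_{n\to\infty}\EE_p[\mathbf R_{t_n}h_n]\le\inf_\omega\EE_p[h+\omega]=\EE_p[\mathbf R_th].\]
The claim follows from the uniform convexity of $\LL^p$.

Let $\mathbf P_t$ be the composition of these operators over all colors, and put
\[\tau(h,t)=\min\big\{t,\ \EE_p[h]-\EE_p[\mathbf P_th]\big\}\ge0 .\]
If $t>0$ and $\tau=0$, then every replacement was trivial. In that case $\mathbf P_th=h$ is a diffeomorphism over every disk, hence everywhere. Write $g_s$ for the deformation of Theorem~\ref{thmmain}. By part (iii) and a partition of unity there is a continuous function $s(g,\tau)$ on $\HH^p\times[0,1]$ such that $s(g,0)=0$, $0<s\le\tau$ for $\tau>0$, and $\EE_p[g_s]\le\EE_p[g]+\tau$. The required deformation sends $(h,t)$ to $g_{s(g,\tau)}$, where $g=\mathbf P_th$ and $\tau=\tau(h,t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cortop}]
By Theorem~\ref{thmmain} the mapping $h\mapsto h_1$ is a homotopy inverse of the inclusion. Let $\X$ be connected. By Yagasaki~\cite{Ya}, each component $\mathcal C$ of $\HH$ is an $\ell^2$-manifold. It has the homotopy type of a circle if $\X$ is a disk or an annulus, and is contractible otherwise. The deformation preserves $\mathcal C$, so $\mathcal M=\mathcal C\cap\HH^p_{\loc}$ is a component of $\HH^p_{\loc}$ with the same homotopy type. It is separable and completely metrizable, being closed in $\mathcal C\times\W^{1,p}_{\loc}$. Since $\ell^2$-manifolds are classified by homotopy type~\cite{Sa}, it suffices to show that $\mathcal M$ is one.

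Given an open cover of $\mathcal M$, there is a continuous $t(h)>0$ such that each path $h_s$, $0\le s\le t(h)$, lies in one member of the cover. The mapping $h\mapsto h_{t(h)}$ factors through the absolute neighborhood retract (ANR) $\mathcal C\times(0,1]$. By Hanner's domination theorem~\cite{Han}, $\mathcal M$ is an ANR.

We now use Toru\'nczyk's criterion~\cite{To} in the following form~\cite{Sa}. A separable completely metrizable ANR is an $\ell^2$-manifold if, for every open cover, any mappings $f_n$ from the cubes $[0,1]^n$ into it can be replaced by mappings $f_n'$ that are close with respect to the cover and have locally finite images.

Exhaust $\X$ by compact sets $K_i$, each in the interior of the next. Choose disks $B_i$ whose doubles lie in $K_{i+1}\setminus K_i$. Give $\mathcal M$ a metric in which mappings that agree on $K_i$ are at distance at most $2^{-i}$. Let $e\colon\mathcal M\to(0,1]$ be $1$-Lipschitz, and such that the balls of radius $e(h)$ about $h$ refine the cover. Let $\lambda_i\colon\mathcal M\to[0,1]$ be continuous, with $\lambda_i=1$ where $2^{-i}\le e/4$ and $\lambda_i=0$ where $2^{-i}\ge e/2$. Take a smooth flow $\Pi_i^s$, supported in the double of $B_i$, that contracts $B_i$ to its center. By compactness there are times $T_{n,i}$ such that every mapping in the image of $f_n$ oscillates by at most $1/n$ on $\Pi_i^{T_{n,i}}(B_i)$.

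Define $f_n'(u)$ by precomposing $f_n(u)$ with all the mappings $\Pi_i^s$, where $s=\lambda_i(f_n(u))\,T_{n,i}$. It is within $e(f_n(u))/2$ of $f_n(u)$. Suppose that $f'_{n_k}(u_k)\to h\in\mathcal M$ with $n_k\to\infty$. Then $e(f_{n_k}(u_k))\ge e(h)/2$ for large $k$, so $\lambda_i(f_{n_k}(u_k))=1$ for a fixed large $i$. This forces $h$ to be constant on $B_i$, which is absurd. Hence the images of the mappings $f_n'$ are locally finite.
\end{proof}

\section{Open questions}

\begin{questionstar}
Is there an analogue of Theorem~\ref{thmmain} for domains in $\R^3$?
\end{questionstar}

\begin{questionstar}
Can the deformation of Theorem~\ref{thmmain} be defined on all proper monotone mappings of $\X$ onto $\Y$? Step~1 does not apply to them, because the harmonic replacement can be discontinuous when a fiber over $\partial D$ is not a point.
\end{questionstar}

\begin{thebibliography}{99}

\bibitem{AN} G. Alessandrini and V. Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. \textbf{158} (2001), 155--171.

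\bibitem{AS} G. Alessandrini and M. Sigalotti, \emph{Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci. Fenn. Math. \textbf{26} (2001), 249--266.

\bibitem{Ba} J. M. Ball, \emph{Singularities and computation of minimizers for variational problems}, in: Foundations of Computational Mathematics, Cambridge Univ. Press, 2001, 1--20.

\bibitem{BMN} P. Bauman, A. Marini, and V. Nesi, \emph{Univalent solutions of an elliptic system of partial differential equations arising in homogenization}, Indiana Univ. Math. J. \textbf{50} (2001), 747--757.

\bibitem{Ca} D. Campbell, \emph{Diffeomorphic approximation of planar Sobolev homeomorphisms in Orlicz--Sobolev spaces}, J. Funct. Anal. \textbf{273} (2017), 125--205.

\bibitem{CGSS} D. Campbell, L. Greco, R. Schiattarella, and F. Soudsk\'y, \emph{Diffeomorphic approximation of planar Sobolev homeomorphisms in rearrangement invariant spaces}, ESAIM Control Optim. Calc. Var. \textbf{27} (2021), Paper 90.

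\bibitem{CHT} D. Campbell, S. Hencl, and V. Tengvall, \emph{Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian}, Adv. Math. \textbf{331} (2018), 748--829.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Width and finite extinction time of Ricci flow}, Geom. Topol. \textbf{12} (2008), 2537--2586.

\bibitem{Du} P. Duren, \emph{Harmonic mappings in the plane}, Cambridge Univ. Press, 2004.

\bibitem{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{Han} O. Hanner, \emph{Some theorems on absolute neighborhood retracts}, Ark. Mat. \textbf{1} (1951), 389--408.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford Univ. Press, 1993.

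\bibitem{He} S. Hencl, \emph{Ball--Evans approximation problem: recent progress and open problems}, arXiv:2502.01336.

\bibitem{HP} S. Hencl and A. Pratelli, \emph{Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms}, J. Eur. Math. Soc. \textbf{20} (2018), 597--656.

\bibitem{HV} S. Hencl and B. Vejnar, \emph{Sobolev homeomorphism that cannot be approximated by diffeomorphisms in $W^{1,1}$}, Arch. Ration. Mech. Anal. \textbf{219} (2016), 183--202.

\bibitem{IKO} T. Iwaniec, L. V. Kovalev, and J. Onninen, \emph{Diffeomorphic approximation of Sobolev homeomorphisms}, Arch. Ration. Mech. Anal. \textbf{201} (2011), 1047--1067; arXiv:1009.0286.

\bibitem{IKOhopf} T. Iwaniec, L. V. Kovalev, and J. Onninen, \emph{Hopf differentials and smoothing Sobolev homeomorphisms}, Int. Math. Res. Not. (2012), no.~14, 3256--3277.

\bibitem{LM} R. Luke and W. K. Mason, \emph{The space of homeomorphisms on a compact two-manifold is an absolute neighborhood retract}, Trans. Amer. Math. Soc. \textbf{164} (1972), 275--285.

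\bibitem{Mu} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. (2) \textbf{72} (1960), 521--554.

\bibitem{OA} OpenAI, \emph{Strong diffeomorphic approximation in three dimensions for $1\le p\le2$} and \emph{Strong diffeomorphic approximation in three dimensions for $p>2$}, preprints, September 2026, github.com/openai/math.

\bibitem{PS1} A. Petrunin and S. Stadler, \emph{Monotonicity of saddle maps}, arXiv:1707.02367.

\bibitem{PS2} A. Petrunin and S. Stadler, \emph{Metric minimizing surfaces revisited}, arXiv:1707.09635.

\bibitem{Sa} K. Sakai, \emph{Topology of infinite-dimensional manifolds}, Springer, 2020.

\bibitem{To} H. Toru\'nczyk, \emph{Characterizing Hilbert space topology}, Fund. Math. \textbf{111} (1981), 247--262.

\bibitem{Wi} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. \textbf{5} (1971), 299--308.

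\bibitem{Ya} T. Yagasaki, \emph{Homotopy types of homeomorphism groups of noncompact $2$-manifolds}, Topology Appl. \textbf{108} (2000), 123--136.

\end{thebibliography}

\end{document}
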